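\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Mb}{\mathbf{M}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\tv}[1]{\|#1\|}
\newcommand{\dpr}[1]{\langle #1\rangle}
\newcommand{\dbr}[1]{\llbracket #1\rrbracket}
\newcommand{\ws}{\overset{*}{\rightharpoonup}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}
\DeclareMathOperator{\Div}{div}
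\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Skew mean curvature flow via slip trajectories]{Global weak solutions to the skew mean curvature flow\\ via slip trajectories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The skew mean curvature flow moves a surface of codimension two with velocity $JH$, its mean curvature vector turned by a right angle. We construct global weak solutions in every dimension, in every complete oriented Riemannian manifold, and from every integral cycle of finite mass. They coincide with the classical flow as long as that flow is smooth, compact and embedded. This extends the theory of Jerrard and Smets from curves in $\R^3$ to vortex membranes. We first solve the law with friction, $v=JH+\alpha H$ with $\alpha>0$. Here the solution consists of integral varifolds that obey a Brakke inequality, together with an integral current in space-time. Neither law is a gradient flow. The construction therefore uses a rate-independent scheme for ``slip trajectories'', of the kind introduced by Rindler for dislocations, and steers it by a loading that is computed from the current mean curvature.
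\end{abstract}

\maketitle

\section{Introduction}

Vorticity in an ideal fluid or a superfluid often concentrates on thin sets of codimension two, and to leading order such a set moves by local self-induction. For curves in $\R^3$ this is the binormal curvature flow of Da Rios~\cite{DaRios}. Its counterpart in higher dimensions, the \emph{skew mean curvature flow}, is the Hamiltonian flow of the area functional~\cite{HallerVizman}. It describes vortex membranes~\cite{Shashikanth,Khesin} and is the expected motion of vortices in the Gross--Pitaevskii equation~\cite{Jerrard}.

The classical theory has advanced considerably. Smooth solutions exist for a short time~\cite{SongSun,Song}, and there are local and global results for small data~\cite{HuangTataru,HuangLiTataru}. For large data singularities do occur: a product of two round spheres of different dimensions collapses in finite time~\cite{KhesinYang}.

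Less is known about weak solutions. Jerrard~\cite{Jerrard} gave a measure-theoretic formulation in all dimensions. For curves in $\R^3$, Jerrard and Smets~\cite{JerrardSmets} introduced a notion based on oriented varifolds and proved global existence and weak--strong uniqueness. Their solutions are limits of smooth flows, which for curves exist for all times. This route is closed for membranes, and to our knowledge the global existence of weak solutions has remained open in every ambient dimension $n\ge4$.

The present work solves this problem (Theorem~\ref{thm:skew}) and proves the corresponding weak--strong uniqueness (Theorem~\ref{thm:unique}). On the way we obtain solutions with much more structure in the presence of friction (Theorem~\ref{thm:friction}). That result appears to be new also for curves in $\R^3$. We now describe the equations and the method.

\subsection*{Law of motion}

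Let $\Sigma_t$ be an oriented surface of codimension two with mean curvature vector $H$, and let $J$ be the positive rotation by a right angle in its normal plane. We consider the normal velocity
\begin{equation}\label{eq:law}
  v=JH+\alpha H,\qquad \alpha\ge0 .
\end{equation}
For $\alpha=0$ this is the skew mean curvature flow. For $\alpha>0$ and curves in $\R^3$ it is, after a change of time scale, the local part of Schwarz's model~\cite{Schwarz} for superfluid vortex lines with mutual friction against a normal fluid at rest. Smooth solutions lose area at the rate $\alpha\int|H|^2$. The term $JH$ does no work, so it does not come from a dissipation potential.

\subsection*{Slip trajectories}

Our starting point is Rindler's treatment of dislocation motion~\cite{Rindler21,Rindler23}. Its central idea is to regard the surface traced out in space-time, an integral current called the \emph{slip trajectory}, as the primary unknown. One time step minimizes over elementary slips. The energy depends on the accumulated slip, and every slip is charged for the area that it sweeps. A bound on the total swept area then yields compactness of the trajectories.

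This point of view suits~\eqref{eq:law} for a specific reason. The rate at which a surface of codimension two sweeps area is a vector density, obtained by turning $v$ through a right angle. For $\alpha=0$, the law~\eqref{eq:law} thus says that the slip rate is the divergence of the surface tension stress. The first quantity is linear in the trajectory and the second is linear in the associated varifold.

\subsection*{Feedback loading}

The evolutions in~\cite{Rindler21} are rate-independent and follow a prescribed loading. We keep that type of scheme, but let the loading depend on the solution. The loading is a finite list of target values for the accumulated slip, the mass distribution and the swept area. Each step selects an integral current that minimizes area plus a penalty for missing the targets. The stability of this minimizer gives it a bounded mean curvature $H$. We then move the targets at the rates that the velocity $JH+\alpha H$ would produce.

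The surface itself is never transported, so its singularities do not obstruct the scheme. The main estimate (Proposition~\ref{prop:energy}) shows that the minimizers nevertheless keep up with the targets. This mechanism is an instance of extremal, or proximal, aiming from control theory~\cite{KrasovskiiSubbotin,CLSW}.

\subsection*{Weak solutions}

For every $\alpha\ge0$ we obtain integral cycles $T_t$ and oriented varifolds $V_t$ carrying them, which satisfy~\eqref{eq:law} in a weak form together with the energy inequality; see Definition~\ref{def:sol}. For $\alpha>0$ the varifolds are integral, with weights $\mu_t\ge\tv{T_t}$, and there is a single velocity field $v$ such that
\[
\left\{\begin{aligned}
 &\text{\textbf{Transport:}} && (\ee_0+v)\wedge T_t\dd t\ \text{ is a slip trajectory},\\
 &\text{\textbf{Force balance:}} && \alpha v\,\mu_t-Jv\,\tv{T_t}=(1+\alpha^2)H\mu_t,\\
 &\text{\textbf{Brakke inequality:}} && \partial_t\mu_t+\Div(v\mu_t)\le-\dpr{H,v}\,\mu_t .
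\end{aligned}\right.
\]
The trajectory is needed to identify $v$. A priori, coinciding sheets of opposite orientation could have different velocities, and we exclude this by using the rectifiability of the limit trajectory.

\subsection*{Other notions of solution}

For mean curvature flow, weak solutions go back to Brakke~\cite{Brakke}. Ilmanen~\cite{Ilmanen} coupled them with a space-time current, and we use his argument for the integrality of limits. His elliptic regularization relies on the gradient-flow structure. Recently, \v{C}e\v{s}\'ik, Kampschulte and Rindler~\cite{CKR} used Young measures over space-time currents to construct gradient flows with rate-dependent dissipation potentials. Our uniqueness proof follows the relative energy method of~\cite{JerrardSmets}; see~\cite{FHLS} for its use in multiphase mean curvature flow. We replace the explicit computation for curves by a variational argument that works in all dimensions.

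\subsection*{Outline of the paper}

Section~\ref{sc:notation} collects the tools from geometric measure theory. Section~\ref{sc:flows} defines weak solutions and states the results. The scheme is set up and estimated in Section~\ref{sc:scheme}, and we pass to the limit in Section~\ref{sc:existence}. Section~\ref{sc:unique} proves weak--strong uniqueness.

\section{Notation and preliminaries}\label{sc:notation}

Throughout, $M$ is a complete, oriented, smooth Riemannian manifold without boundary, of dimension $n\ge3$, and $k:=n-2$.

\subsection{Planes and rotations}

Let $\G$ be the bundle over $M$ whose fibre $\G_x$ consists of the unit simple $k$-vectors at $x$, that is, of the oriented $k$-planes. For $(x,\xi)\in\G$ and a vector field $Y$, we write $Y^\perp$ for the component of $Y$ normal to $\xi$, and $\Div_\xi Y$ for the trace of $\nabla Y$ on $\xi$. Define $J_\xi$ by
\[
  \dpr{J_\xi Y,Z}=\vol(Y\wedge Z\wedge\xi).
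\]
This map is antisymmetric, vanishes on the plane $\xi$, and satisfies $J_\xi^2Y=-Y^\perp$ and $J_{-\xi}=-J_\xi$. To a $k$-form $\omega$ we associate the vector field $X_\omega$ with $\iota_{X_\omega}\vol=d\omega$. Then
\begin{equation}\label{eq:X}
  d\omega(Z\wedge\xi)=\dpr{J_\xi X_\omega,Z}.
\end{equation}

\subsection{Integral currents and varifolds}

We refer to~\cite{Simon} for the following notions. By $\I_j(M)$ we denote the locally integral $j$-currents $T=\vec T\tv{T}$ with $\Mb(T)+\Mb(\partial T)<\infty$, where $\Mb$ is the mass. Supports need not be compact. An \textbf{oriented varifold} is a finite measure $V$ on $\G$, and its \textbf{weight} is its projection to $M$. Each $T\in\I_k(M)$ has an oriented varifold, the image of $\tv{T}$ under $x\mapsto(x,\vec T(x))$. Forgetting orientations turns it into an integral varifold. We say that $T$ has \textbf{mean curvature} $H$ if
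\[
  \int\Div_{\vec T}Y\dd\tv{T}=-\int\dpr{H,Y}\dd\tv{T}
\]
for all smooth, compactly supported $Y$, and likewise for varifolds. Weak* convergence of measures is tested with compactly supported continuous functions.

We use three classical compactness results.
\begin{enumerate}[(i)]
\item (Federer--Fleming, see~\cite[Theorem~27.3]{Simon}.) A sequence of locally integral currents with locally bounded masses and boundary masses has a subsequence that converges weakly* to a locally integral current.
\item (Allard~\cite[Theorem~6.4]{Allard}.) A sequence of integral varifolds with bounded masses and with mean curvatures bounded in $L^2$ has a subsequence that converges to an integral varifold. An integral varifold is determined by its weight.
\item (See~\cite[Theorem~4.4.2]{Hutchinson}.) If $V_j\ws V$ are Radon measures and $\sup_j\int|h_j|^2\dd V_j<\infty$, then $h_jV_j\ws hV$ along a subsequence, for some $h\in L^2(V)$. Moreover, $\int g|h|^2\dd V\le\liminf_j\int g|h_j|^2\dd V_j$ for every lower semicontinuous $g\ge0$.
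\end{enumerate}
These statements are local, and they transfer to $M$ by isometric embedding.

\subsection{Currents in space-time}

Let $\ee_0$ be the unit time vector on $\R\times M$, and let $\mathbf p$ be the projection to $M$. Adapting~\cite{Rindler21,Rindler23}, we call a locally integral $(1+k)$-current $S$ on $\R\times M$ a \textbf{slip trajectory} from $T_0$ if it is supported in $\{t\ge0\}$ and $\partial S=-\delta_0\times T_0$. Its \textbf{variation} on an interval $I$ is the swept area
\[
  \Var(S;I):=\int_{I\times M}|\mathbf p(\vec S)|\dd\tv{S}.
\]
The next lemma is a form of an observation of Mugnai and R\"oger~\cite{MugnaiRoger}; see also~\cite{StuvardTonegawa}.

\begin{lemma}\label{lem:tangent}
Let $F$ be a vector-valued Radon measure on an open subset of $\R\times M$ whose divergence is a Radon measure. Let $\Gamma$ be countably $\Hc^d$-rectifiable with locally finite measure, and assume $F\llcorner\Gamma=a\,\Hc^d\llcorner\Gamma$. Then $a(y)$ is tangent to $\Gamma$ for $\Hc^d$-almost every $y\in\Gamma$.
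\end{lemma}

\begin{proof}
We may work in a chart with the Euclidean metric. Almost every $y\in\Gamma$ is a Lebesgue point of $a$ at which $\Gamma$ has an approximate tangent space $\mathrm T_y\Gamma$ and at which
\[
  |F|(B_r(y)\setminus\Gamma)=o(r^d),\qquad |\Div F|(B_r(y))=O(r^d);
\]
see~\cite[\S3, \S11]{Simon}. For a test function $\varphi$ put $\varphi_r:=\varphi((\,\cdot-y)/r)$. Then $r^{1-d}\int\nabla\varphi_r\cdot\mathrm dF$ is $O(r)$, and it converges to $\int_{\mathrm T_y\Gamma}\nabla\varphi\cdot a(y)\dd\Hc^d$. So this integral vanishes for every $\varphi$, which forces $a(y)\in\mathrm T_y\Gamma$.
\end{proof}

\section{Generalized flows}\label{sc:flows}

\subsection{Assumptions and setup}

The data are a friction coefficient $\alpha\ge0$ and an initial cycle
\[
  T_0\in\I_k(M),\qquad\partial T_0=0,\qquad m_0:=\Mb(T_0).
\]
If $\Sigma_t$ is a smooth compact solution of~\eqref{eq:law} and $\omega$ is a $k$-form, then~\eqref{eq:X} gives
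\[
  \frac{\mathrm d}{\mathrm dt}\int_{\Sigma_t}\omega
  =\int_{\Sigma_t}\dpr{JX_\omega,JH+\alpha H}\dd\Hc^k
  =\int_{\Sigma_t}-\Div_{\Sigma_t}X_\omega+\alpha\dpr{JX_\omega,H}\dd\Hc^k .
\]
This identity is the basis of the definition.

\subsection{Weak formulation}

\begin{definition}\label{def:sol}
A \textbf{generalized flow} with friction $\alpha$ from $T_0$ consists of a weakly* continuous family of cycles $T_t\in\I_k(M)$, $t\ge0$, starting at $T_0$, and a measurable family of oriented varifolds $V_t$. If $\alpha>0$, it also includes a vector field $h\in L^2(V_t\dd t)$ with $h(t,x,\xi)$ normal to $\xi$. We require the following for all smooth, compactly supported $k$-forms $\omega$ and vector fields $Y$.
\begin{enumerate}
\item[\textup{\textbf{(C)}}] \textbf{Compatibility:} $T_t(\omega)=\int\omega(\xi)\dd V_t$ for almost every $t$.
\item[\textup{\textbf{(H)}}] \textbf{Curvature:} If $\alpha>0$, then $\int\Div_\xi Y\dd V_t=-\int\dpr{h,Y}\dd V_t$ for almost every $t$.
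\item[\textup{\textbf{(E)}}] \textbf{Energy inequality:} For almost every $t$,
\[
  V_t(\G)+\alpha\int_0^t\!\!\int|h|^2\dd V_s\dd s\le m_0 .
\]
\item[\textup{\textbf{(M)}}] \textbf{Motion:} For every $t$,
\[
  T_t(\omega)-T_0(\omega)=\int_0^t\!\!\int-\Div_\xi X_\omega+\alpha\dpr{J_\xi X_\omega,h}\dd V_s\dd s .
\]
\end{enumerate}
For $\alpha=0$ the terms containing $h$ are omitted.
\end{definition}

For $M=\R^3$ and $\alpha=0$ we have $X_\omega=\operatorname{curl}\omega$, and this is the formulation of~\cite{JerrardSmets}. By (C), (E) and lower semicontinuity, $\Mb(T_t)\le m_0$ for every $t$.

\subsection{Existence and uniqueness of solutions}

Our main result is the following.

\begin{theorem}\label{thm:skew}
Let $\alpha=0$. Every integral $k$-cycle $T_0$ of finite mass is the initial value of a generalized flow on $[0,\infty)$. Given $\delta>0$, the flow can be chosen such that
\begin{equation}\label{eq:defect}
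  V_t(\G)\le\Mb(T_t)+\delta\qquad\text{for almost every $t$.}
\end{equation}
\end{theorem}

It will be deduced from the result with friction.

\begin{theorem}\label{thm:friction}
Let $\alpha>0$. There are a generalized flow from $T_0$, finite measures $\mu_t\ge\tv{T_t}$ for $t\ge0$ with $\mu_0=\tv{T_0}$, and a vector field $v\in L^2(\mu_t\dd t)$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item For almost every $t$, the unoriented varifold underlying $V_t$ is integral, has weight $\mu_t$ and mean curvature $H\in L^2(\mu_t)$, and $v$ is normal to it.
\item The current $S:=(\ee_0+v)\wedge T_t\dd t$ is a slip trajectory from $T_0$, and
\[
  \Var(S;[s,t])\le m_0\sqrt{(\alpha+\alpha^{-1})(t-s)} .
\]
\item For almost every $t$,
\[
  \alpha v\,\mu_t-J_{\vec T_t}v\,\tv{T_t}=(1+\alpha^2)H\mu_t .
\]
In particular, $v=JH+\alpha H$ wherever $\mu_t=\tv{T_t}$.
\item For all $0\le s<t$ and all nonnegative $f\in C^1_c(M)$,
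\[
  \mu_t(f)-\mu_s(f)\le\int_s^t\!\!\int\dpr{\nabla f-fH,v}\dd\mu_r\dd r .
\]
\end{enumerate}
\end{theorem}

For an oriented submanifold $\Sigma$, let $\hat\Sigma\subset\G$ be the set of its oriented tangent planes.

\begin{theorem}\label{thm:unique}
Let $\alpha\ge0$, and let $(\Sigma_t)_{t\in[0,t_*]}$ be a smooth solution of~\eqref{eq:law} consisting of compact, embedded, oriented submanifolds without boundary. Put $D_t:=\min\{1,\dist(\,\cdot\,,\hat\Sigma_t)\}$ on $\G$. There is a constant $C$ such that every generalized flow with friction $\alpha$ satisfies
\[
  \int D_t^2\dd V_t\le C\int D_0(x,\vec T_0(x))^2\dd\tv{T_0}(x)
  \qquad\text{for almost every $t\le t_*$.}
\]
If $T_0=\dbr{\Sigma_0}$, then $T_t=\dbr{\Sigma_t}$ for all $t\le t_*$, and $V_t$ is the oriented varifold of $\Sigma_t$ for almost every $t\le t_*$.
\end{theorem}

\begin{remark}
For $M=\R^3$ and $\alpha=0$, existence and weak--strong uniqueness are due to~\cite{JerrardSmets}. As in that work, we do not claim for $\alpha=0$ that $V_t$ is rectifiable, or that one may take $\delta=0$ in~\eqref{eq:defect}. We also make no uniqueness claim after a singularity or a self-intersection has occurred.
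\end{remark}

\begin{remark}
Generalized flows without friction do not simply disappear at a singularity. Let $M=\R^n$, let $T_0$ have compact support, and suppose $T_0(\omega)\ne0$ for a form $\omega$ with linear coefficients. This means that the fluid impulse is nonzero. Take a cutoff function $\chi$ that equals one near the origin, and test (M) with $\omega_r:=\chi(x/r)\omega$. Since $|\nabla X_{\omega_r}|\le C/r$, we get $T_t(\omega_r)\to T_0(\omega)$ as $r\to\infty$. Hence $T_t\ne0$ for all $t$.
\end{remark}

\section{Time-incremental approximation scheme}\label{sc:scheme}

Let $\alpha>0$. Fix a sequence $(f_j)\subset C^\infty_c(M;[0,\infty))$ that is dense in the $C^1$-norm among the nonnegative functions in $C^1_c(M)$. Fix also smooth, compactly supported $(k+1)$-forms $\theta_j$ that are uniformly dense among the continuous, compactly supported ones. The scheme depends on $N\in\N$ and on a time step $\tau>0$, which is chosen in Proposition~\ref{prop:apriori}.

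\subsection{Time-incremental minimization}

A \textbf{state} is a triple $q=(R,\sigma,\mu)$. Here $R\in\I_{k+1}(M)$ is the accumulated slip, $\sigma\ge0$ is the swept area, and $\mu$ is a finite measure with
\[
  \mu\ge\tv{T},\qquad\text{where}\quad T:=T_0+\partial R .
\]
We call $\nu:=\mu-\tv{T}$ the \textbf{spare mass}. A state is \textbf{reachable} from $q$ if it has the form
\[
  (R+W,\ \sigma+\Mb(W),\ \mu')
\]
for an elementary slip $W\in\I_{k+1}(M)$ and some measure $\mu'$. A \textbf{loading} is a vector $\ell=(z,\zeta,b)\in\R^N\times\R^N\times\R$. The energy is
\[
  \Ec(\ell,q):=\Mb(T)+\mu(M)+\frac N2\Bigl(\sum_{j=1}^N(R(\theta_j)-z_j)^2+\sum_{j=1}^N(\mu(f_j)-\zeta_j)^2+(\sigma-b)_+^2\Bigr).
\]
We start from $q^0:=(0,0,\tv{T_0})$ and $\ell^1:=(0,(\tv{T_0}(f_j))_{j\le N},0)$. For $i=1,2,\dots$ we solve
\begin{equation}\label{eq:IP}\tag{IP}
  q^i\ \text{ minimizes }\ \Ec(\ell^i,\,\cdot\,)\ \text{ among the states reachable from }q^{i-1}.
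\end{equation}
The next loading $\ell^{i+1}$ is defined in~\eqref{eq:load} below. We write $W^i$ for the minimizing slip and $E^i:=\Ec(\ell^i,q^i)$. Every state is reachable from itself, so $E^1\le 2m_0$.

\begin{lemma}
For every $q^{i-1}$ and $\ell^i$, problem~\eqref{eq:IP} has a solution.
\end{lemma}

\begin{proof}
Along a minimizing sequence, $\Mb(T)$, $\mu(M)$ and $\Mb(W)$ are bounded, the last because of the term $(\sigma-b)_+^2$. Hence also $\Mb(\partial W)$ is bounded, and a subsequence of the pairs $(W,\mu)$ converges weakly*. The limit slip is integral, and the constraint $\mu\ge\tv{T}$ persists by lower semicontinuity. The two sums in $\Ec$ are continuous along the sequence, and the other three terms are lower semicontinuous.
\end{proof}

\subsection{Discrete stability and energy estimate}

We drop the index $i$ for the moment. To the minimizer $q=(R,\sigma,\mu)$ we associate
\[
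  \theta:=N\sum_{j=1}^N(R(\theta_j)-z_j)\theta_j,\qquad
  \phi:=N\sum_{j=1}^N(\mu(f_j)-\zeta_j)f_j,\qquad
  \psi:=N(\sigma-b)_+ .
\]
The form $\theta$ and the function $\phi$ are smooth and compactly supported, and $\psi\ge0$ is a number.

\begin{lemma}\label{lem:stab}
The following hold.
\begin{enumerate}[\upshape(i)]
\item $\phi\ge-1$ on $M$, and $\phi=-1$ at $\nu$-almost every point.
\item The cycle $T$ has a mean curvature $H$, which is normal to $\vec T$ and satisfies
\begin{equation}\label{eq:Hbound}
  |H|\le\|\nabla\phi\|_\infty+\|\theta\|_\infty+\psi .
\end{equation}
\item Every bounded Borel field $Y$ normal to $\vec T$ satisfies
\begin{equation}\label{eq:stab}
  \int(2+\phi)\dpr{H,Y}\dd\tv{T}\le\int\dpr{\nabla\phi,Y}+\theta(Y\wedge\vec T)+\psi|Y|\dd\tv{T}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Ad (i).} Replacing $\mu$ by $\mu+r\delta_x$ with $r\downarrow0$ gives $1+\phi(x)\ge0$. Replacing $\mu$ by $\mu+r\nu$ with $|r|<1$ gives $\int(1+\phi)\dd\nu=0$.

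\step{Ad (ii) and (iii).} Let $Y$ be a smooth, compactly supported vector field with flow $\Phi_r$. For $r>0$ we append to the minimizing slip $W$ the surface swept out by the flow:
\[
  W_r:=W+\Phi_*(\dbr{(0,r)}\times T).
\]
This slip produces the cycle $T_r=(\Phi_r)_*T$, and we complete it to a reachable state by $\mu_r:=\tv{T_r}+\nu$. The area formula gives
\begin{align*}
  \Mb(W_r)&\le\Mb(W)+r\int|Y^\perp|\dd\tv{T}+o(r),\\
  W_r(\theta_j)&=W(\theta_j)+r\int\theta_j(Y\wedge\vec T)\dd\tv{T}+o(r),\\
  \tv{T_r}(f)&=\tv{T}(f)+r\int f\Div_{\vec T}Y+\dpr{\nabla f,Y}\dd\tv{T}+o(r),
\end{align*}
the last for $f=f_j$ and for $f=1$. As $\Ec$ is nondecreasing in $\sigma$, minimality implies
\[
  0\le\int(2+\phi)\Div_{\vec T}Y+\dpr{\nabla\phi,Y}+\theta(Y\wedge\vec T)+\psi|Y^\perp|\dd\tv{T}.
\]
With $Z:=(2+\phi)Y$ this reads
\begin{equation}\label{eq:stab0}
  -\int\Div_{\vec T}Z\dd\tv{T}\le\int\dpr{\nabla\phi,Y^\perp}+\theta(Y\wedge\vec T)+\psi|Y^\perp|\dd\tv{T}.
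\end{equation}
By (i) we have $2+\phi\ge1$. So $Z$ is an arbitrary test field and $|Y^\perp|\le|Z^\perp|$. Applying~\eqref{eq:stab0} to $\pm Y$, we see that
\[
  \Bigl|\int\Div_{\vec T}Z\dd\tv{T}\Bigr|\le\bigl(\|\nabla\phi\|_\infty+\|\theta\|_\infty+\psi\bigr)\int|Z^\perp|\dd\tv{T}.
\]
Duality in $L^1(\tv{T})$ gives (ii). The left-hand side of~\eqref{eq:stab0} now equals $\int(2+\phi)\dpr{H,Y}\dd\tv{T}$. Both sides are continuous in $Y\in L^1(\tv{T})$, and (iii) follows by density.
\end{proof}

We can now close the feedback loop. Set $v^i:=J_{\vec T^i}H^i+\alpha H^i$ and
\begin{equation}\label{eq:load}
  \ell^{i+1}:=\ell^i+\tau\dot\ell^i,\qquad\dot\ell^i=(\dot z^i,\dot\zeta^i,\dot b^i),
\end{equation}
where
\begin{align*}
  \dot z^i_j&:=\int\theta_j(v^i\wedge\vec T^i)\dd\tv{T^i},\\
  \dot\zeta^i_j&:=\int\dpr{\nabla f_j,v^i}-\alpha f_j|H^i|^2\dd\tv{T^i}-N\nu^i(f_j),\\
  \dot b^i&:=\int|v^i|\dd\tv{T^i}.
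\end{align*}
These are the rates of change of slip, mass and swept area under the velocity $v^i$. The additional term $-N\nu^i(f_j)$ quickly removes the spare mass from the targets.

\begin{proposition}\label{prop:energy}
For every $i\ge1$,
\[
  E^{i+1}+\tau\Bigl(2\alpha\int|H^i|^2\dd\tv{T^i}+N\nu^i(M)\Bigr)\le E^i+\frac N2\tau^2|\dot\ell^i|^2 .
\]
\end{proposition}

\begin{proof}
We test~\eqref{eq:IP} at step $i+1$ with $q^i$. The gradient of $\Ec$ with respect to $\ell$ is $N$-Lipschitz, so
\[
  E^{i+1}\le\Ec(\ell^{i+1},q^i)\le E^i-\tau A+\frac N2\tau^2|\dot\ell^i|^2 .
\]
Here, dropping the index $i$ again,
\[
  A=\int\theta(v\wedge\vec T)+\dpr{\nabla\phi,v}-\alpha\phi|H|^2+\psi|v|\dd\tv{T}-N\int\phi\dd\nu .
\]
The antisymmetry of $J$ gives $\dpr{H,v}=\alpha|H|^2$. Thus~\eqref{eq:stab} with $Y=v$ shows that the first integral is at least $2\alpha\int|H|^2\dd\tv{T}$. By Lemma~\ref{lem:stab}~(i), the last term equals $N\nu(M)$.
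\end{proof}

\subsection{A-priori estimates}

We will choose $\tau$ such that $N/\tau\in\N$. For $t\in[(i-1)\tau,i\tau)$ with $1\le i\le N/\tau$, we denote the objects of step $i$ by
\[
  \bar R^N_t,\quad\bar\sigma^N_t,\quad\bar\mu^N_t,\quad\bar\nu^N_t,\quad\bar T^N_t,\quad\bar H^N,\quad\bar v^N .
\]
Let $\bar V^N_t$ be the oriented varifold of $\bar T^N_t$. For $t\ge N$ all these objects are set to zero. Put $K:=2m_0+1$ and $\varepsilon_N:=\sqrt{2K/N}+N^{-2}$.

\begin{proposition}\label{prop:apriori}
For every $N$ there is $\tau>0$ with $N/\tau\in\N$ such that, for all $t\in[0,N)$,
\begin{equation}\label{eq:bounds}
  \Mb(\bar T^N_t)+\bar\mu^N_t(M)\le K,\qquad
  \int_0^N\Bigl(2\alpha\int|\bar H^N|^2\dd\bar V^N_s+N\bar\nu^N_s(M)\Bigr)\dd s\le K .
\end{equation}
Moreover, for all $t\in[0,N)$ and $j\le N$,
\begin{gather}
  \Bigl|\bar R^N_t(\theta_j)-\int_0^t\!\!\int\theta_j(\bar v^N\wedge\xi)\dd\bar V^N_s\dd s\Bigr|\le\varepsilon_N,\label{eq:trackR}\\
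  \bigl|\bar\mu^N_t(f_j)-Z^N_j(t)\bigr|\le\varepsilon_N,\label{eq:trackmu}\\
  \Mb(\bar R^N_t)\le\bar\sigma^N_t\le\int_0^t\!\!\int|\bar v^N|\dd\bar V^N_s\dd s+\varepsilon_N,\label{eq:tracks}
\end{gather}
where
\[
  Z^N_j(t):=\tv{T_0}(f_j)+\int_0^t\Bigl(\int\dpr{\nabla f_j,\bar v^N}-\alpha f_j|\bar H^N|^2\dd\bar V^N_s-N\bar\nu^N_s(f_j)\Bigr)\dd s .
\]
\end{proposition}

\begin{proof}
Suppose that $E^i\le K$. Then $\Mb(T^i)+\mu^i(M)\le K$, and each of the squared quantities in $\Ec$ has modulus at most $\sqrt{2K/N}$. By~\eqref{eq:Hbound} it follows that $|\dot\ell^i|\le C_N$. The constant $C_N\ge1$ depends on $N$, $\alpha$, $m_0$ and the test functions, but not on $i$ or $\tau$.

Choose $\tau\le(NC_N)^{-2}$ with $N/\tau\in\N$. Summing Proposition~\ref{prop:energy}, we obtain by induction on $i\le N/\tau$ that
\[
  E^{i+1}+\tau\sum_{l=1}^i\Bigl(2\alpha\int|H^l|^2\dd\tv{T^l}+N\nu^l(M)\Bigr)
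  \le2m_0+\frac12N^2\tau C_N^2\le K .
\]
This proves~\eqref{eq:bounds}.

For $t\in[(i-1)\tau,i\tau)$, the loading $\ell^i$ differs by at most $\tau C_N\le N^{-2}$ from the sum of $\ell^1$ and the integral over $[0,t]$ of the piecewise constant rates. Together with the bound on the squared quantities, this gives~\eqref{eq:trackR}--\eqref{eq:tracks}. The first inequality in~\eqref{eq:tracks} is the triangle inequality.
\end{proof}

Since $|\bar v^N|^2=(1+\alpha^2)|\bar H^N|^2$, the Cauchy--Schwarz inequality and~\eqref{eq:bounds} give
\begin{equation}\label{eq:vL1}
  \int_s^t\!\!\int|\bar v^N|\dd\bar V^N_r\dd r\le C\sqrt{t-s},
\end{equation}
with $C$ independent of $N$. By~\eqref{eq:tracks}, the swept area is therefore bounded on bounded time intervals.

\section{Proof of the existence theorems}\label{sc:existence}

\subsection{Passage to the limit}

We pass to subsequences without relabelling.

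\begin{proposition}\label{prop:limit}
There are a generalized flow $(T_t,V_t,h)$ from $T_0$ and finite measures $\mu_t\ge\tv{T_t}$, with $\mu_0=\tv{T_0}$, such that
\[
  \bar T^N_t\ws T_t,\quad\bar\mu^N_t\ws\mu_t\quad\text{for all $t$},\qquad
  \bar V^N_t\dd t\ws V:=V_t\dd t .
\]
For almost every $t$, the weight of $V_t$ is $\mu_t$. With $u:=J_\xi h+\alpha h$, we have for all $t$ that
\begin{equation}\label{eq:R}
  \bar R^N_t\ws R_t,\qquad R_t(\theta):=\int_0^t\!\!\int\theta(u\wedge\xi)\dd V_s\dd s .
\end{equation}
Finally, for all $0\le s<t$ and all nonnegative $f\in C^1_c(M)$,
\begin{equation}\label{eq:Brakke}
  \mu_t(f)-\mu_s(f)\le\int_s^t\!\!\int\dpr{\nabla f,u}-\alpha f|h|^2\dd V_r\dd r .
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step 1: Varifolds.}
By~\eqref{eq:bounds}, the measures $\bar V^N_t\dd t$ subconverge, and the limit has the form $V_t\dd t$ with $V_t(\G)\le K$. Also $\bar H^N\bar V^N_t\dd t\ws hV$ for some $h\in L^2(V)$. Since $J_\xi$ is continuous on $\G$, it follows that $\bar v^N\bar V^N_t\dd t\ws uV$. The $L^2$-bound excludes concentration in time, so these convergences may be restricted to any bounded time interval. The normality of $\bar H^N$ and the identity (H) are linear conditions with continuous coefficients, and they pass to the limit.

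\step{Step 2: Mass measures.}
For fixed $j$, the functions $Z^N_j$ have bounded variation on bounded intervals, uniformly in $N$, by~\eqref{eq:bounds} and~\eqref{eq:vL1}. By Helly's theorem and a diagonal argument, they converge at every $t$, for all $j$. From~\eqref{eq:trackmu} and the mass bound we get $\bar\mu^N_t\ws\mu_t$ for all $t$, with $\mu_0=\tv{T_0}$. Since $\int_0^N\bar\nu^N_t(M)\dd t\le K/N$, the weight of $V_t$ is $\mu_t$ for almost every $t$.

In $Z^N_j(t)-Z^N_j(s)$ the spare mass appears with a negative sign, and we discard it. Step~1 and the lower semicontinuity of the $L^2$-norm then give~\eqref{eq:Brakke} for $f=f_j$. The general case follows by density.

As $M$ is complete, there are cutoff functions $0\le f\le1$ that exhaust $M$ and whose gradients tend to zero uniformly. Inserting them into~\eqref{eq:Brakke} with $s=0$ yields (E).

\step{Step 3: Currents.}
By~\eqref{eq:trackR} and Step~1, $\bar R^N_t(\theta_j)\to R_t(\theta_j)$ for all $t$ and $j$. The masses of $\bar R^N_t$ are bounded by~\eqref{eq:tracks} and~\eqref{eq:vL1}, so~\eqref{eq:R} holds. Hence
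\[
  \bar T^N_t\ws T_t:=T_0+\partial R_t\qquad\text{for all $t$.}
\]
This family is weakly* continuous. Each $T_t$ is an integral cycle by the Federer--Fleming theorem, and $\tv{T_t}\le\mu_t$ by lower semicontinuity. Condition (C) holds for the approximations and passes to the limit. Finally,~\eqref{eq:X} gives
\[
  d\omega(u\wedge\xi)=\dpr{X_\omega,h}+\alpha\dpr{J_\xi X_\omega,h}.
\]
Together with $T_t(\omega)-T_0(\omega)=R_t(d\omega)$ and (H), this proves (M).
\end{proof}

\begin{proposition}\label{prop:traj}
The current $S$ given by $S(\beta):=\int\beta\bigl((\ee_0+u)\wedge\xi\bigr)\dd V$ is a slip trajectory from $T_0$.
\end{proposition}

\begin{proof}
We concatenate the elementary slips and the intervals of rest between them:
\[
  S^N:=\sum_{i=1}^{N/\tau}\Bigl(\delta_{(i-1)\tau}\times W^i+\dbr{((i-1)\tau,i\tau)}\times T^i\Bigr).
\]
Since $\partial W^i=T^i-T^{i-1}$, the boundary of $S^N$ in $\{t<N\}$ is $-\delta_0\times T_0$. The mass of $S^N$ in $[0,t]\times M$ is at most $Kt+\bar\sigma^N_t$, which is bounded in $N$. So $S^N$ subconverges to a slip trajectory from $T_0$.

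To identify the limit, let $\chi\in C^\infty_c(\R)$, and let $\omega$ and $\theta$ be test forms on $M$ of degrees $k$ and $k+1$. For large $N$,
\[
  S^N(\chi\dd t\wedge\omega)=\int_0^\infty\chi\,\bar T^N_t(\omega)\dd t,\qquad
  S^N(\chi\theta)=-\int_0^\infty\chi'\,\bar R^N_t(\theta)\dd t .
\]
By (C) and~\eqref{eq:R}, these converge to $S(\chi\dd t\wedge\omega)$ and $S(\chi\theta)$. Such forms span a dense subspace, so the limit is $S$.
\end{proof}

\begin{proposition}\label{prop:integral}
For almost every $t$, the unoriented varifold underlying $V_t$ is integral.
\end{proposition}

\begin{proof}
We argue as in~\cite{Ilmanen}. Along a subsequence, $\bar\nu^N_t(M)\to0$ for almost every $t$, and then $\tv{\bar T^N_t}\ws\mu_t$. Put $a_N(t):=\int|\bar H^N|^2\dd\bar V^N_t$. By Fatou's lemma, $\liminf_Na_N(t)<\infty$ for almost every $t$. For such $t$, Allard's theorem shows that $\mu_t$ is the weight of an integral varifold $U_t$. As $U_t$ is determined by $\mu_t$, the unoriented varifolds of $\bar T^N_t$ converge to $U_t$ along every subsequence on which $a_N(t)$ is bounded.

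Let $g\in C_c(\G)$ be even in $\xi$, and let $\Lambda>0$. We have shown that
\[
  \bigl|\bar V^N_t(g)-U_t(g)\bigr|\,\mathbf 1_{\{a_N\le\Lambda\}}(t)\to0\qquad\text{for almost every $t$.}
\]
The set $\{a_N>\Lambda\}$ has measure at most $K/(2\alpha\Lambda)$, and the masses are bounded. Hence $\bar V^N_t(g)\to U_t(g)$ in $L^1_{\mathrm{loc}}$ with respect to $t$. This gives $V_t(g)=U_t(g)$ for almost every $t$, and we conclude by using countably many $g$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:friction}}

\textit{Step 1: The two orientations.}
Put $m:=\mu_t\dd t$. By Proposition~\ref{prop:integral}, we can choose a Borel orientation $\xi=\xi(t,x)$ of the tangent planes of $\mu_t$ such that
\[
  V=m\otimes(p_+\delta_\xi+p_-\delta_{-\xi}),\qquad p_++p_-=1,\qquad\rho:=p_+-p_-\ge0 .
\]
By (C), $T_t=\rho\,\xi\,\mu_t$ for almost every $t$. Let $h_\pm$ and $u_\pm$ be the values of $h$ and $u$ at $\pm\xi$. By (H), the mean curvature of $\mu_t$ is $H=p_+h_++p_-h_-$. Define the normal fields
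\[
  v:=p_+u_++p_-u_-,\qquad w:=p_+u_+-p_-u_- .
\]
Then $H,v\in L^2(m)$, so (i) holds. The trajectory from Proposition~\ref{prop:traj} is
\begin{equation}\label{eq:S}
  S=(\rho\,\ee_0+w)\wedge\xi\;m .
\end{equation}

\step{Step 2: Both orientations have the same velocity.}
Consider the vector measure $F:=(\ee_0+v)m$ on $(0,\infty)\times M$. By~\eqref{eq:Brakke}, the distribution $\Div F$ is nonpositive on products $\chi(t)f(x)$ of nonnegative test functions. Mollifying in time extends this to all nonnegative test functions. Hence $\Div F$ is a Radon measure.

Let $\Gamma$ be the $(k+1)$-rectifiable set carrying $S$. If $A\subset\Gamma$ is $\Hc^{k+1}$-null, then almost every time slice of $A$ is $\Hc^k$-null by the coarea formula. Since $\mu_t$ is $k$-rectifiable, this gives $m(A)=0$. So Lemma~\ref{lem:tangent} applies, and $\ee_0+v$ is tangent to $\Gamma$ at $m$-almost every point of $\Gamma$.

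The $(k+1)$-vector in~\eqref{eq:S} is a multiple of $\vec S$ on $\Gamma$, and it vanishes off $\Gamma$. Therefore, $m$-almost everywhere,
\[
  0=(\ee_0+v)\wedge(\rho\,\ee_0+w)\wedge\xi=(\ee_0+v)\wedge(w-\rho v)\wedge\xi .
\]
The part containing $\ee_0$ shows that $(w-\rho v)\wedge\xi=0$. As $w-\rho v$ is normal to $\xi$, we conclude that
\[
  0=w-\rho v=2p_+p_-(u_+-u_-).
\]
Hence $u=v$ holds $V$-almost everywhere.

\step{Step 3: Conclusion.}
Inverting the relations $v=(\alpha\pm J_\xi)h_\pm$ on the normal plane gives
\[
  (1+\alpha^2)h_\pm=(\alpha\mp J_\xi)v\qquad\text{wherever $p_\pm>0$.}
\]
Averaging with the weights $p_\pm$ yields $(1+\alpha^2)H=\alpha v-\rho J_\xi v$, which is (iii). It follows that
\[
  \dpr{H,v}=\frac{\alpha|v|^2}{1+\alpha^2}=\alpha|h|^2\qquad\text{$V$-almost everywhere.}
\]
Thus~\eqref{eq:Brakke} is (iv). Since $w=\rho v$, formula~\eqref{eq:S} becomes $S=(\ee_0+v)\wedge T_t\dd t$. Its variation on $[s,t]$ is $\int_s^t\int|v|\dd\tv{T_r}\dd r$. By (E) we have $\int|v|^2\dd m\le(\alpha+\alpha^{-1})m_0$, and the Cauchy--Schwarz inequality completes the proof of (ii).\qed

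\subsection{Proof of Theorem~\ref{thm:skew}}

\textit{Step 1: Vanishing friction.}
Let $\alpha_j\downarrow0$, and let $(T^j_t,V^j_t,h^j)$ be generalized flows from $T_0$ with friction $\alpha_j$. By (E),
\begin{equation}\label{eq:vanish}
  \alpha_j\int_s^t\!\!\int|h^j|\dd V^j_r\dd r\le m_0\sqrt{\alpha_j(t-s)} .
\end{equation}
So (M) shows that the functions $t\mapsto T^j_t(\omega)$ are equicontinuous for each test form $\omega$. We also have $\Mb(T^j_t)\le m_0$. By the Arzel\`a--Ascoli and Federer--Fleming theorems, a subsequence satisfies $T^j_t\ws T_t$ for all $t$, where $(T_t)$ is a weakly* continuous family of integral cycles. We may also assume $V^j_t\dd t\ws V_t\dd t$, with $V_t(\G)\le m_0$ almost everywhere. Conditions (C) and (M) pass to the limit, and the friction term disappears by~\eqref{eq:vanish}. This is a generalized flow with $\alpha=0$.

\step{Step 2: Small defect.}
We use a restarting device that is familiar from dissipative solutions in fluid mechanics. The set $\{t:\Mb(T_t)\le m_0-\delta\}$ is closed by lower semicontinuity, and it does not contain $0$. If it is empty, then~\eqref{eq:defect} holds. Otherwise let $t_1>0$ be its minimum. Then~\eqref{eq:defect} holds on $[0,t_1)$, and we continue with a new flow from $T_{t_1}$. The concatenation is a generalized flow from $T_0$. We repeat the procedure with $\Mb(T_{t_1})$ in place of $m_0$. Each restart lowers the mass bound by at least $\delta$, so there are only finitely many restarts.\qed

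\section{Proof of the uniqueness theorem}\label{sc:unique}

\subsection{Relative energy}

Let $d_t$ be the distance to $\Sigma_t$, and choose $r_0>0$ such that $\{d_t<r_0\}$ is a tubular neighborhood for all $t\le t_*$. Extend the orientation of $\Sigma_t$ to a section $\bar\xi_t$ of $\G$ over this neighborhood, by parallel transport along normal geodesics. Take a smooth nonincreasing $\chi\colon[0,\infty)\to[0,1]$ with $\chi(s)=1-s$ near $0$ and $\chi(s)=0$ for $s\ge r_0^2/2$. Using the Euclidean inner product of $k$-vectors, define
\[
  \omega_t(\xi):=\chi(d_t^2)\dpr{\bar\xi_t,\xi},\qquad
  L_t(x,\xi):=1-\omega_t(\xi)=1-\chi(d_t^2)+\tfrac12\chi(d_t^2)|\xi-\bar\xi_t|^2 .
\]
The function $L$ is smooth, and
\begin{equation}\label{eq:L}
  C^{-1}D_t^2\le L_t\le CD_t^2 .
\end{equation}
Here and below, constants depend only on $M$, $\alpha$ and the smooth solution.

Put $X:=X_{\omega_t}$. Let $B$ be a smooth, time-dependent, compactly supported vector field that equals the mean curvature of $\Sigma_t$ on $\Sigma_t$. For a generalized flow we consider
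\[
  \mathcal F(t):=m_0-\alpha\int_0^t\!\!\int|h|^2\dd V_s\dd s-T_t(\omega_t).
\]
By (C) and (E),
\begin{equation}\label{eq:F}
  \int L_t\dd V_t\le\mathcal F(t)\quad\text{for almost every $t$},\qquad
  \mathcal F(0)=\int L_0(x,\vec T_0)\dd\tv{T_0}.
\end{equation}
By (M), the function $\mathcal F$ is absolutely continuous. We differentiate it and add $\alpha$ times the identity (H) for $Y=B$. This gives
\[
  \mathcal F'(t)=\int-\alpha|h|^2+\alpha\dpr{h,B^\perp-J_\xi X}+\Div_\xi(X+\alpha B)-\partial_t\omega_t(\xi)\dd V_t .
\]
Young's inequality then yields
\begin{equation}\label{eq:Fprime}
  \mathcal F'(t)\le\int G_t\dd V_t,\qquad
  G_t:=\frac\alpha4|B^\perp-J_\xi X|^2+\Div_\xi(X+\alpha B)-\partial_t\omega_t(\xi).
\end{equation}
The function $G$ is smooth and compactly supported. We will show that, up to an exact form, it is bounded by a multiple of $L$. For an oriented submanifold $\Sigma'$, we write $\int_{\Sigma'}G$ for the integral of $G$ evaluated at the oriented tangent planes of $\Sigma'$.

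\subsection{Second-order vanishing}

\begin{lemma}\label{lem:second}
Let $t\mapsto\Sigma_t'$ be a connected component of $\Sigma_t$, let $\Phi_r$ be the flow of a smooth, compactly supported vector field, and put $\Sigma^r_t:=\Phi_r(\Sigma'_t)$. Then $\int_{\Sigma^r_t}G_t=O(r^2)$ as $r\to0$.
\end{lemma}

\begin{proof}
The function
\[
  \mathcal L(r,t):=\int_{\Sigma^r_t}L_t=\Hc^k(\Sigma^r_t)-\int_{\Sigma^r_t}\omega_t
\]
is smooth and nonnegative, and it vanishes for $r=0$. Hence $\partial_r\mathcal L(0,t)=0$ for all $t$, and so $\partial_t\mathcal L=O(r^2)$.

Let $H^r$ and $v^r$ be the mean curvature and the normal velocity of $\Sigma^r_t$, and consider the normal field $a:=H^r+JX$ on $\Sigma^r_t$. By~\eqref{eq:X}, the first variation of $\int L_t$ at $\Sigma^r_t$ in a direction $Z$ is $-\int\dpr{a,Z}$. In particular,
\begin{equation}\label{eq:dtL}
  \partial_t\mathcal L=-\int_{\Sigma^r_t}\partial_t\omega_t-\int_{\Sigma^r_t}\dpr{a,v^r}\dd\Hc^k .
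\end{equation}
For $r=0$ the surface minimizes $\int L_t$, so $a=0$ there. This means $JX=-H^0$ and $X^\perp=JH^0$. Together with~\eqref{eq:law}, it follows that the three fields
\[
  a,\qquad B^\perp+JX,\qquad v^r-(X+\alpha B)^\perp
\]
vanish for $r=0$, and are therefore $O(r)$.

Now integrate the divergence in $G_t$ by parts and substitute $H^r=a-JX$. Using $\dpr{JX,X}=0$ and~\eqref{eq:dtL}, we obtain
\[
  \int_{\Sigma^r_t}G_t=\int_{\Sigma^r_t}\frac\alpha4|B^\perp+JX|^2+\dpr{a,v^r-(X+\alpha B)^\perp}\dd\Hc^k+\partial_t\mathcal L .
\]
Every term on the right is $O(r^2)$.
\end{proof}

\begin{lemma}\label{lem:exact}
For every $t\le t_*$ there is a smooth, compactly supported $(k-1)$-form $\eta_t$ such that $|G_t-d\eta_t(\xi)|\le CL_t$ on $\G$, with $C$ independent of $t$.
\end{lemma}

\begin{proof}
We omit the index $t$ and work in the tubular neighborhood.

\step{Step 1: Reduction to a form.}
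Let $g(x)$ be the gradient of $G(x,\cdot)$ on the fibre $\G_x$ at $\bar\xi(x)$. It is a $k$-vector orthogonal to $\bar\xi(x)$. The $k$-form
\[
  \beta(\xi):=G(x,\bar\xi)\dpr{\bar\xi,\xi}+\dpr{g,\xi}
\]
satisfies $|G-\beta(\xi)|\le C|\xi-\bar\xi|^2$. By Lemma~\ref{lem:second}, $\int_{\Phi_r(\Sigma')}\beta=O(r^2)$ for every component $\Sigma'$ and every flow $\Phi_r$.

At order zero this says that $\beta$ has integral zero over every component. So its pullback to $\Sigma$ equals $d\eta_0$ for some $(k-1)$-form $\eta_0$ on $\Sigma$. At order one it says that $\int_\Sigma\iota_Yd\beta=0$ for all vector fields $Y$, whence
\begin{equation}\label{eq:dbeta}
  d\beta(Y\wedge\bar\xi)=0\qquad\text{on $\Sigma$, for all $Y$.}
\end{equation}

\step{Step 2: Removing the exact part.}
Let $\pi$ be the projection onto $\Sigma$, and let $\mathcal K$ be the homotopy operator of the retraction along normal geodesics. The homotopy formula gives
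\[
  \beta=d\eta+\gamma,\qquad\eta:=\pi^*\eta_0+\mathcal K\beta,\qquad\gamma:=\mathcal K\,d\beta .
\]
The retraction fixes $\Sigma$, so all components of $\gamma$ vanish at the points of $\Sigma$. Hence so do their derivatives along $\Sigma$. For a normal vector $Y$ at a point of $\Sigma$, it follows from~\eqref{eq:dbeta} that
\[
  (\nabla_Y\gamma)(\bar\xi)=d\gamma(Y\wedge\bar\xi)=d\beta(Y\wedge\bar\xi)=0 .
\]
Taylor's formula now yields $|\gamma(\xi)|\le C(\dist(x,\Sigma)^2+|\xi-\bar\xi|^2)$. Thus $|G-d\eta(\xi)|\le CL$ over $\{\dist(\cdot,\Sigma)\le r_0/2\}$. We cut off $\eta$ outside this set, where $L$ is bounded away from zero.

Finally, $\eta_0$ can be chosen smoothly in $t$. To do so, pull back to $\Sigma_0$ and apply a fixed right inverse of $d$ on exact forms, as provided by Hodge theory. All constants are then uniform in $t$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unique}}

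Since $T_t$ is a cycle, (C) gives $\int d\eta_t(\xi)\dd V_t=0$ for almost every $t$. By~\eqref{eq:Fprime}, Lemma~\ref{lem:exact} and~\eqref{eq:F},
\[
  \mathcal F'(t)\le C\int L_t\dd V_t\le C\mathcal F(t).
\]
Gronwall's lemma, together with~\eqref{eq:L} and~\eqref{eq:F}, proves the stability estimate.

If $T_0=\dbr{\Sigma_0}$, then $V_t$ is concentrated on $\hat\Sigma_t$ for almost every $t$. So $T_t$ is supported in $\Sigma_t$ for almost every $t$, and by weak* continuity for every $t\le t_*$. By the constancy theorem, $T_t$ is an integer combination of the components of $\Sigma_t$. The coefficients are continuous in $t$, so they remain equal to one. Condition (C) then identifies $V_t$ with the oriented varifold of $\Sigma_t$.\qed

\end{document}
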